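\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{COR}[TEO]{Corollary}
\theoremstyle{definition}
\newtheorem{REM}[TEO]{Remark}

\newcommand\proj{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\II{\mathcal I}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title{A characterization of curves on abelian surfaces by Gaussian maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Wahl and of Arbarello, Bruno and Sernesi, the first Gaussian map detects the curves lying on K3 surfaces and their limits. We prove a theorem of this kind for abelian surfaces. A canonical curve of genus at least 11 and Clifford index at least 3, projected from a line and satisfying the analogues of the theorems of Noether and Petri, is a hyperplane section of an abelian surface if and only if three explicit Gaussian conditions hold. This characterizes all curves of gonality at least 13 on abelian surfaces. Colombo, Frediani and Pareschi conjectured that the condition on the second Gaussian map should suffice by itself. We prove a weak form of this: in genus at least 38 and gonality at least 17, curves on abelian surfaces fill up smooth connected components of the scheme defined by that condition.
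\end{abstract}

\maketitle

\section{Introduction}

If a curve $C$ lies on a K3 surface, its first Gaussian map $\gamma^1:\wedge^2H^0(K)\to H^0(K^3)$ is not surjective (\cite{wahl87}, \cite{bm}). Conversely, by \cite{wahl97} and \cite{abs}, a Brill-Noether-Petri curve of genus at least 12 for which $\gamma^1$ is not surjective lies on a K3 surface or on a limit of K3 surfaces.

In \cite{cf} Colombo and Frediani asked whether the second Gaussian map $\gamma^2:I_2(K)\to H^0(K^4)$ also detects curves on surfaces. They showed that it is surjective for general K3 sections of high genus. It is also surjective for the general curve of genus at least 18 (\cite{ccm}).

For abelian surfaces the situation is different. Let $C$ be a curve of genus $g$ on an abelian surface $X$, and put $V=H^0(K)$. Then $V$ contains the pencil $U=H^0(\Omega^1_X)$ and the subspace $W$, of codimension two, cut out by $|\OO_X(C)|$. Colombo, Frediani and Pareschi proved in \cite{cfp} that the image of $\gamma^2$ lies in $S^2U\cdot H^0(K^2)$. They conjectured that for sufficiently Brill-Noether general curves this property characterizes hyperplane sections of abelian surfaces. To our knowledge no converse to their theorem was known, even under further hypotheses.

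The purpose of this paper is to prove such a converse. For a curve $C$, a pencil $U=\langle u,v\rangle\subset V$ and a subspace $W\subset V$ of codimension two, consider the conditions
\begin{align}
\gamma^1(W\wedge V)&\subset U\cdot H^0(K^2),\tag{G1}\label{G1}\\
\gamma^2(I_2(K))&\subset S^2U\cdot H^0(K^2),\tag{G2}\label{G2}\\
\{V,\gamma^1(u\wedge v)\}&\subset S^3U\cdot H^0(K^2).\tag{G3}\label{G3}
\end{align}
Here $\{\ ,\ \}$ is the first Gaussian map of the pair $(K,K^3)$. Condition \eqref{G2} is the one in the conjecture, and the necessity of \eqref{G1} is also essentially contained in \cite{cfp}. Condition \eqref{G3} is an analogue of the classical Reiss relation among the curvatures of a plane curve (\cite{gh}, chapter 5).

In theorem (\ref{main}) we prove that these conditions hold for some $U$ if and only if the curve $C\subset\proj^{g-3}$, embedded by $W$, is a hyperplane section of an abelian surface. We assume that $g\geq11$, that $C$ has Clifford index at least 3, and that $C\subset \proj^{g-3}$ is quadratically normal with ideal generated by quadrics. No Petri condition is needed and, unlike in the K3 case, no limits of surfaces occur.

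In corollary (\ref{all}) we deduce a necessary and sufficient condition for an arbitrary curve of gonality at least 13 to lie on an abelian surface.

In theorem (\ref{local}) we consider \eqref{G2} alone. We show that, for $g\geq 38$ and gonality at least 17, the curves on abelian surfaces form a union of connected components of the scheme defined by \eqref{G2}, and that these components are smooth. We do not prove that the other components, if there are any, consist of Brill-Noether special curves. So the conjecture of \cite{cfp} remains open in its full form.

The starting point of the proofs is that any base point free pencil $U\subset V$ determines a germ of surface $Y\supset C$, obtained by gluing open sets of $\C^2$ by translations. We try to extend the elements of $W$ to meromorphic functions on $Y$ with a simple pole along $C$. The first obstruction is measured by \eqref{G1}, and the derivatives of the second one along the constant vector fields are measured by \eqref{G2} and \eqref{G3}.

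The difficulty is that the vanishing theorem of \cite{abs}, which removes the obstructions in the K3 case, concerns the complete canonical embedding. We show that \eqref{G2} and \eqref{G3} allow one to prolong the second obstruction from $W$ to $V$ in such a way that this theorem applies. We then prove that there are no further obstructions.

The interpretation of Gaussian maps through ribbons comes from \cite{bm} and \cite{voi}. The scheme of integrating a ribbon order by order, and of algebraizing the result by quadrics, comes from \cite{wahl97} and \cite{abl}.

\section{Preliminaries on Gaussian maps}

Let $C$ be a smooth non-hyperelliptic complex projective curve of genus $g$, with canonical bundle $K$. Put $V=H^0(K)$ and $I_2(K)=\ker(S^2V\to H^0(K^2))$. In a local coordinate $x$ write $\alpha=a\,dx$, $\beta=b\,dx$ and $\rho=r\,dx^3$. Up to nonzero constants, the Gaussian maps that we use are
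\begin{gather*}
\gamma^1(\alpha\wedge\beta)=(a'b-ab')\,dx^3,\qquad \{\alpha,\rho\}=(3a'r-ar')\,dx^5,\\
\gamma^2\Big(\sum\alpha_i\beta_i\Big)=\sum a_i'b_i'\,dx^4\qquad\text{for }\sum\alpha_i\beta_i\in I_2(K).
\end{gather*}
We write $\langle\ ,\ \rangle$ for the Serre duality pairing.

\begin{LEM}\label{residues}
Let $U\subset V$ be a base point free pencil and let $m\geq1$. A section $\sigma\in H^0(K^{m+2})$ lies in $S^mU\cdot H^0(K^2)$ if and only if, for every basis $u,v$ of $U$,
$$\sum_{v(p)=0}\Res_p\frac{\sigma}{u^mv}=0.$$
\end{LEM}
\proof
The exact sequence
$$0\to S^{m-1}U\otimes K\to S^mU\otimes K^2\to K^{m+2}\to0$$
identifies $H^0(K^{m+2})/S^mU\cdot H^0(K^2)$ with $S^{m-1}U\otimes H^1(K)=S^{m-1}U$. Lift $\sigma$ to $u^m\otimes(\sigma/u^m)$ near the zeros of $v$, and to $v^m\otimes(\sigma/v^m)$ elsewhere. The resulting cocycle shows that the image of $\sigma$ in $S^{m-1}(U/\langle v\rangle)$ is $u^{m-1}$ times the above sum, up to sign. An element of $S^{m-1}U$ is zero if and only if all these images are zero.
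\qed\\

For a very ample subspace $W\subset V$, let $I(W)\subset\operatorname{Sym}W$ be the ideal of $C\subset\proj(W^*)$ and let $N_W$ be its normal bundle. The Euler sequence gives an exact sequence
\begin{equation}\label{euler}
0\to\mathcal D\to W^*\otimes K\to N_W\to0,
\end{equation}
where $\mathcal D$ is the bundle of differential operators of order at most one on $K$. By Serre duality, the induced map
\begin{equation}\label{toN}
W^*\otimes H^1(K^{1-k})\to H^1(N_W\otimes K^{-k})
\end{equation}
is dual to the inclusion $H^0(N_W^*\otimes K^{k+1})\subset W\otimes H^0(K^k)$.

For $F\in S^nW$ put $dF=\sum w_i\otimes(\partial F/\partial w_i)_{|C}\in W\otimes H^0(K^{n-1})$, where the $w_i$ form a basis of $W$. If $F\in I(W)$, then $dF\in H^0(N_W^*\otimes K^n)$. If $F\in I(W)^2$, then $dF=0$.

\begin{TEO}[\cite{abs}]\label{ABS}
If $g\geq11$ and $\operatorname{Cliff}(C)\geq3$, the ideal sheaf of $C\subset\proj^{g-1}$ satisfies $H^1(\II_C^2(n))=0$ for $n\geq3$. Hence $d:I(V)_n\to H^0(N_V^*\otimes K^n)$ is surjective for $n\geq3$.
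\end{TEO}

We say that a subspace $W\subset V$ is \emph{quadratic} if $S^2W\to H^0(K^2)$ is surjective and $I(W)$ is generated by quadrics. The first property implies that $W$ is very ample. It also implies that $S^nW\to H^0(K^n)$ is surjective for all $n\geq2$, by Noether's theorem and the inclusion $V\cdot W\subset W\cdot W$.

\section{Main theorem}

\begin{TEO}\label{main}
Let $C$ be a curve of genus $g\geq11$ and Clifford index at least $3$, and let $W\subset H^0(K)$ be a quadratic subspace of codimension two. The following are equivalent.
\begin{enumerate}
\item The curve $C\subset\proj(W^*)=\proj^{g-3}$ is a hyperplane section of an abelian surface $X\subset\proj^{g-2}$.
\item There is a pencil $U\subset H^0(K)$ satisfying \eqref{G1}, \eqref{G2} and \eqref{G3}.
\end{enumerate}
Every pencil as in \emph{(2)} is the restriction of $H^0(\Omega^1_X)$ for a surface $X$ as in \emph{(1)}.
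\end{TEO}

The proof has three steps. We first interpret the three conditions on a flat neighbourhood of $C$. We then use them to extend the embedding to a triple curve. Finally we show that this triple curve lies on a surface, and we identify the surface.

Since $W$ is very ample, $\gamma^1(W\wedge V)$ has no base points. So a pencil satisfying \eqref{G1} is base point free.

Let then $U=\langle u,v\rangle$ be any base point free pencil. The local primitives $z=(\int u,\int v)$ are immersions of $C$ in $\C^2$ which differ by translations. Choose a $\mathcal C^\infty$ line subbundle of $C\times\C^2$ transverse to the tangent directions. Near its zero section the maps $(p,\nu)\mapsto z(p)+\nu$ are local diffeomorphisms. They define a complex surface $Y\supset C$ with local coordinates $(x,y)$, unique up to translation, such that $dx_{|C}=u$ and $dy_{|C}=v$. We call $Y$ the \emph{flat neighbourhood} of $(C,U)$. Its tangent bundle is trivial.

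Put $\II=\OO_Y(-C)$. We restrict all sheaves to $C$ and use the classical topology. The form $dy\wedge dx$ identifies $\II^k/\II^{k+1}$ with $K^{-k}$ for every $k\in\Z$. For $w\in U$ let $\partial_w$ be the constant vector field whose normal component along $C$ is $w$. Thus $\partial_u=\partial/\partial y$ and $\partial_v=-\partial/\partial x$. The induced map $\partial_w:\OO_Y/\II^2\to\OO_C$ is multiplication by $w$ on $\II/\II^2=K^{-1}$.

Let $\ob:V\to H^1(\OO_Y/\II^2)$ be the coboundary of
$$0\to\OO_Y/\II^2\to\II^{-1}/\II^2\to K\to0.$$
For $\alpha,\beta\in V$ and $w\in U$ define
$$B(\alpha,\beta)=\langle\ob(\alpha)_{|C},\beta\rangle,\qquad G_w(\alpha,\beta)=\langle\partial_w\ob(\alpha),\beta\rangle .$$
A change of basis of $U$ only multiplies these forms by nonzero constants.

\begin{LEM}\label{forms}
The form $B$ is skew-symmetric, $B(u,v)\neq0$, and the forms $G_w$ are symmetric. Moreover:
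\begin{enumerate}
\item \eqref{G1} holds if and only if $B(W,V)=0$;
\item \eqref{G2} holds if and only if $G_w$ vanishes on $I_2(K)$ for all $w\in U$;
\item \eqref{G3} holds if and only if $G_w(w,V)=0$ for all $w\in U$.
\end{enumerate}
\end{LEM}
\proof
Near a zero of $v$ the function $x$ is a coordinate on $C$, and $C$ has an equation $y=h(x)$. Put $t=h'=v/u$, $\alpha=a\,dx$ and $\beta=b\,dx$. There we lift $\alpha$ to the function $a(x)/(y-h(x))$.

Away from the zeros of $v$, the lines $y=\text{const}$ are transverse to $C$. So a point of $Y$ is given by a point of $C$ and a displacement $\tau$ in the $x$ direction. There we lift $\alpha$ to $-(\alpha/v)/\tau$.

On a punctured disc around a zero of $v$, the difference of the two lifts at the point $(x+\tau,h(x))$ is
\begin{multline*}
\frac{a(x+\tau)}{h(x)-h(x+\tau)}+\frac{a}{t\tau}=-\Big(\frac{a'}{t}-\frac{at'}{2t^2}\Big)\\
-\tau\Big(\Big(\frac{a'}{2t}\Big)'+a\Big(\frac{t'^2}{4t^3}-\frac{t''}{6t^2}\Big)\Big)+O(\tau^2).
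\end{multline*}
This cocycle represents $\ob(\alpha)$, and $\partial_v=-\partial/\partial\tau$. We multiply by $b\,dx$, take residues and integrate by parts. Up to a common sign we obtain
\begin{align*}
B(\alpha,\beta)&=-\frac12\sum_{v(p)=0}\Res_p\frac{a'b-ab'}{t}\,dx,\\
G_v(\alpha,\beta)&=\sum_{v(p)=0}\Res_p\Big(-\frac{a'b'}{2t}+ab\Big(\frac{t'^2}{4t^3}-\frac{t''}{6t^2}\Big)\Big)dx .
\end{align*}
This proves the symmetry statements, and $a=1$, $b=t$ gives $B(u,v)=g-1$. It also shows that $B(\alpha,\beta)$, and $G_v(Q)$ for $Q\in I_2(K)$, are $-\frac12$ times the sums of lemma (\ref{residues}) for $\gamma^1(\alpha\wedge\beta)$ and $\gamma^2(Q)$.

Finally take $b=t$ and use $\Res\,(at'^2/t^2)\,dx=\Res\,((at')'/t)\,dx$. Since $\gamma^1(v\wedge u)=t'dx^3$, we get
$$G_v(v,\alpha)=-\frac1{12}\sum\Res_p\frac{3a't'-at''}{t}\,dx=-\frac1{12}\sum\Res_p\frac{\{\alpha,\gamma^1(v\wedge u)\}}{u^3v}.$$
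The basis $u,v$ is arbitrary, so the three equivalences follow from lemma (\ref{residues}).
\qed\\

If $v$ has simple zeros and $\alpha=v$, the last sum is a multiple of the sum of the values of $d^2y/dx^2$ at the points where $C$ has a horizontal tangent. This is the reason for comparing \eqref{G3} with the Reiss relation.

The subscheme $mC\subset Y$ has dualizing sheaf $\II^{-m}/\OO_Y$. The map $H^1(K)\to H^1(\II^{-m}/\OO_Y)$ is dual to the surjection $H^0(\OO_{mC})\to H^0(\OO_C)$, so it is injective. We denote by $\Tr:H^1(\II^{-m})\to H^1(\II^{-m}/\OO_Y)\to\C$ the trace, which extends that of $H^1(K)$.

Assume now \eqref{G1}. By lemma (\ref{forms}), $B$ has kernel exactly $W$, and $V=U\oplus W$. So there is a linear lifting
$$f:W\to H^0(\II^{-1}/\II),\qquad\text{and}\qquad H^0(\II^{-1}/\II)=f(W)\oplus\C.$$
Let $o:W\to H^1(K^{-1})$ be the obstruction to lifting $f$ to $\II^{-1}/\II^2$. The image of $o(\alpha)$ in $H^1(\OO_Y/\II^2)$ is $\ob(\alpha)$, hence
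\begin{equation}\label{oG}
\langle o(\alpha),w\beta\rangle=G_w(\alpha,\beta)\qquad(\alpha\in W,\ w\in U,\ \beta\in V).
\end{equation}

\begin{PROP}\label{second}
Assume that $g\geq11$, that $\operatorname{Cliff}(C)\geq3$ and that $W$ is very ample. If \eqref{G1}, \eqref{G2} and \eqref{G3} hold, then the image of $o$ in $H^1(N_W\otimes K^{-2})$ is zero.
\end{PROP}
\proof
We first claim that for $\alpha_1,\alpha_2,\alpha_3\in W$
\begin{equation}\label{cyclic}
\langle o(\alpha_1),\alpha_2\alpha_3\rangle+\langle o(\alpha_2),\alpha_1\alpha_3\rangle+\langle o(\alpha_3),\alpha_1\alpha_2\rangle=0 .
\end{equation}
Indeed, choose local lifts of the $f(\alpha_j)$ to $\II^{-1}/\II^2$. Their products form a $0$-cochain of $\II^{-3}/\OO_Y$. Its coboundary takes values in $\II^{-1}/\OO_Y=K$, where it represents the left hand side of \eqref{cyclic}. The claim follows from the injectivity of $H^1(K)\to H^1(\II^{-3}/\OO_Y)$.

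By \eqref{G2} and Noether's theorem there are classes $\xi_w\in H^1(K^{-1})$, linear in $w\in U$, such that $G_w(\alpha,\beta)=\langle\xi_w,\alpha\beta\rangle$ for all $\alpha,\beta\in V$. Prolong $o$ to $V=U\oplus W$ by
$$\tilde o(\alpha)=o(\alpha)\quad(\alpha\in W),\qquad\tilde o(w)=-2\xi_w\quad(w\in U).$$
View $\tilde o$ as a functional on $V\otimes H^0(K^2)$, and put $\Phi(F)=\langle\tilde o,dF\rangle$ for $F\in S^3V$. Then $\Phi$ vanishes on $S^3W$ by \eqref{cyclic}. For $\alpha,\beta\in W$ and $w\in U$, formula \eqref{oG} gives
\begin{align*}
\Phi(\alpha\beta w)&=G_w(\alpha,\beta)+G_w(\beta,\alpha)-2G_w(\alpha,\beta)=0,\\
\Phi(\alpha w^2)&=G_w(\alpha,w)-4G_w(w,\alpha)=-3G_w(w,\alpha),\\
\Phi(w^3)&=-6G_w(w,w).
\end{align*}
The last two expressions vanish by \eqref{G3}, so $\Phi=0$.

In particular $\tilde o$ vanishes on $d(I(V)_3)$, which is $H^0(N_V^*\otimes K^3)$ by theorem (\ref{ABS}). This space contains $H^0(N_W^*\otimes K^3)$, on which $\tilde o$ agrees with $o$. The description of the dual of \eqref{toN} concludes the proof.
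\qed\\

The next lemma removes all the higher obstructions.

\begin{LEM}\label{higher}
Assume that $g\geq11$, that $\operatorname{Cliff}(C)\geq3$ and that $W\subset V$ is quadratic. For $n\geq4$ the space $H^0(N_W^*\otimes K^n)$ is spanned by the products $r\,dQ$, with $Q\in I(W)_2$ and $r\in H^0(K^{n-2})$.
\end{LEM}
\proof
Let $\theta_1,\dots,\theta_c$ be a basis of a complement of $W$ in $V$, so that $\operatorname{Sym}V=(\operatorname{Sym}W)[\theta_1,\dots,\theta_c]$. Take $\nu\in H^0(N_W^*\otimes K^n)$. By theorem (\ref{ABS}), $\nu=dF$ for some $F\in I(V)_n$, and we may change $F$ by elements of $I(V)^2$.

Since $n\geq4$, a monomial of $F$ of degree at least two in the $\theta_i$ is divisible by a product $\mu\mu'$ of two quadratic monomials, each involving some $\theta_i$. Choose $q,q'\in S^2W$ with $\mu-q,\ \mu'-q'\in I(V)$. Then
$$\mu\mu'\equiv q\mu'+\mu q'-qq'\pmod{I(V)^2},$$
and the right hand side has smaller degree in the $\theta_i$. So we may assume that $F=F_0+\sum\theta_iF_i$ with $F_0,F_i\in\operatorname{Sym}W$.

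As $dF$ lies in $W\otimes H^0(K^{n-1})$, its $\theta_i$-component $F_{i|C}$ is zero. Hence $F_i\in I(W)$, and then also $F_0\in I(W)$. Therefore $\nu=dF_0+\sum\theta_i\,dF_i$, and we conclude because $I(W)$ is generated by quadrics.
\qed\\

A \emph{thickening of order $k\geq2$} of $(C,W)$ consists of the following data:
\begin{itemize}
\item a complex space $C_k\supset C$, locally isomorphic to $C\times\operatorname{Spec}\C[\zeta]/(\zeta^k)$;
\item a line bundle $L_k$ on $C_k$ extending $K$;
\item a section $s\in H^0(L_k)$ with zero scheme $C$;
\item a linear map $f:W\to H^0(L_k)$ lifting the inclusion $W\subset V$.
\end{itemize}

The triple $(C_k,L_k,s)$ is a locally trivial deformation over $\C[s]/(s^k)$ of the sheaf of graded algebras $\bigoplus_{n\in\Z}K^n$. The derivations of degree $-k$ of this sheaf are the sections of $\mathcal D\otimes K^{-k}$. As $H^2$ vanishes on a curve, the triple extends to order $k+1$, and $H^1(\mathcal D\otimes K^{-k})$ acts on the set of its extensions.

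For a given extension, the obstruction to lifting $f$ is a class $o_k\in W^*\otimes H^1(K^{1-k})$. The action changes $o_k$ through the first map of \eqref{euler}. Hence \emph{a thickening of order $k$ extends to order $k+1$ if and only if $o_k$ is in the kernel of \eqref{toN}.}

\begin{PROP}\label{integrate}
Under the hypotheses of lemma \emph{(\ref{higher})}, consider a thickening of order $3$ whose truncation of order $2$ satisfies $H^0(L_2)=f(W)\oplus\C s$. Then there is a smooth projective surface $S\supset C$ such that the pair $(2C,\OO_S(C)_{|2C})$ is isomorphic to $(C_2,L_2)$.
\end{PROP}
\proof
For $Q\in I(W)_2$ the section $Q(f)$ of $L_3^2$ vanishes on $C$, so it lies in $s\cdot H^0(L_2)$. Thus there are $\ell_Q\in W$ and $c_Q\in\C$ such that the quadric
$$F_Q=Q+s\ell_Q+c_Qs^2\in S^2(W\oplus\C s)$$
satisfies $F_Q(f,s)=0$ on $C_3$.

Suppose that the thickening has been extended to order $k\geq3$, with $F_Q(f,s)=0$ on $C_k$ for all $Q$. Extend the triple to order $k+1$ and choose local lifts $f_i$ of $f$. The $F_Q(f_i,s)$ form a $0$-cochain of $K^{2-k}$, whose coboundary represents the contraction of $o_k$ with $dQ$. This contraction is therefore zero in $H^1(K^{2-k})$. Hence $\langle o_k,r\,dQ\rangle=0$ for all $r\in H^0(K^{k-1})$.

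By lemma (\ref{higher}) with $n=k+1$, the class $o_k$ is in the kernel of \eqref{toN}. So the thickening extends to order $k+1$. On this extension $F_Q(f,s)$ lies in $H^0(K^{2-k})=0$, and the induction continues.

Let $Z\subset\proj((W\oplus\C s)^*)$ be the scheme defined by the $F_Q$. Since $W$ is quadratic, $Z\cap\{s=0\}=C$ as schemes. For every $k$ we have a morphism $C_k\to Z\cap\{s^k=0\}$. For $j<k$ it induces maps
$$K^{-j}\twoheadrightarrow\II_{C/Z}^j/\II_{C/Z}^{j+1}\to\II_{C/C_k}^j/\II_{C/C_k}^{j+1}=K^{-j}$$
whose composition is the identity. So all these morphisms are isomorphisms, and $Z$ is a smooth surface along $C$. We take for $S$ a desingularization of the component of $Z$ containing $C$ which is an isomorphism near $C$.
\qed\\

{\em Proof} of (\ref{main}).
Assume (1). Let $U$ be the restriction of $H^0(\Omega^1_X)$. Then $Y$ is a neighbourhood of $C$ in $X$, and $\ob$ factors through the coboundary $V\to H^1(X,\OO_X)$. This coboundary vanishes on $W$, so $B(W,V)=0$. Constant vector fields act as zero on $H^1(X,\OO_X)$, which is spanned by constant $(0,1)$-forms. Therefore
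\begin{equation}\label{Gzero}
G_w=0\qquad\text{for all }w\in U.
\end{equation}
By lemma (\ref{forms}), (2) holds.

Assume (2). The subscheme $2C\subset Y$, the line bundle $\II^{-1}/\II$, the section $s=1$ and the lifting $f$ form a thickening of order 2 with $H^0(L_2)=f(W)\oplus\C s$. For the extension of the triple given by $3C\subset Y$ we have $o_2=o$. By proposition (\ref{second}) the thickening extends to order 3. Let $S$ be the surface given by proposition (\ref{integrate}).

The first order neighbourhoods of $C$ in $S$ and in $Y$ coincide. This has three consequences.
\begin{itemize}
\item The normal bundle of $C$ is $K$. So $C$ is big and nef, and $K_S\cdot C=0$.
\item The bundle $T_{S|C}\cong T_{Y|C}$ is trivial.
\item The composition $V\to H^1(\OO_S)\to H^1(\OO_C)=V^*$ is $B$, which has rank two. So $q(S)\geq2$.
\end{itemize}

If $S$ were birationally ruled, it would map onto a curve $\Gamma$ of genus at least two, and $C$ would dominate $\Gamma$. The differential would give a nonzero map from the trivial bundle $T_{S|C}$ to a line bundle of negative degree, which is absurd.

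So $S$ has a minimal model $\pi:S\to X$ with $K_X$ nef. Write $K_S=\pi^*K_X+E$, where $E$ is effective and supported on the whole exceptional locus. From $K_S\cdot C=0$ we get $E\cdot C=\pi^*K_X\cdot C=0$. Thus $C$ misses the exceptional locus, and $K_X$ is numerically trivial by the Hodge index theorem. Since $q(X)\geq2$, the surface $X$ is abelian.

Put $L=\OO_X(C)$. The image of $H^0(L)$ in $V$ is contained in $\ker B=W$ and has dimension $g-2$, so it equals $W$. Since $H^1(L^n)=0$ for $n\geq1$, we have
\begin{equation}\label{ring}
\Big(\bigoplus_{n\geq0}H^0(L^n)\Big)\Big/(s)=\C\oplus W\oplus\bigoplus_{n\geq2}H^0(K^n).
\end{equation}
The right hand side is generated by $W$. Hence the section ring of $L$ is generated in degree one, and $L$ embeds $X$ in $\proj^{g-2}$ with hyperplane section $C\subset\proj(W^*)$. Finally $\Omega^1_{X|C}$ and $\Omega^1_{Y|C}$ are isomorphic compatibly with their maps to $K$. So $H^0(\Omega^1_X)$ restricts to $U$.
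\qed

\begin{REM}
Condition \eqref{G3} was used only to show that $\Phi=0$. Without it, $\Phi$ still vanishes on $V\cdot S^2W$, which has codimension $3g-2$ in $S^3V$. It also vanishes on the space $J$ of cubics singular along the canonical curve. So \eqref{G3} can be omitted whenever $J+V\cdot S^2W=S^3V$.
\end{REM}

We now show that on an abelian surface the hypothesis on $W$ follows from a bound on the gonality. The second part of the lemma is for the next section. It concerns the second Gaussian map of the surface,
$$\gamma^2_L:I_2(L)\to H^0(S^2\Omega^1_X\otimes L^2).$$

\begin{LEM}\label{seshadri}
Let $C$ be a smooth curve of genus $g$ on an abelian surface $X$, and let $L=\OO_X(C)$.
\begin{enumerate}
\item If $C$ has gonality at least $13$, the section ring of $L$ is generated in degree one, with relations generated by quadrics.
\item If $C$ has gonality at least $17$ and $g\geq38$, then $\gamma^2_L$ is surjective.
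\end{enumerate}
\end{LEM}
\proof
We bound the Seshadri constant $\epsilon(L)$ as in the appendix of \cite{bauer}. For an elliptic curve $D\subset X$, the map $C\to X/D$ shows that $2L\cdot D\geq\operatorname{gon}(C)$. Any other irreducible curve $D$ has geometric genus at least two. So if it has a point of multiplicity $m$, then $D^2\geq m^2-m+2\geq\frac78m^2$. By the Hodge index theorem,
$$\epsilon(L)\geq\min\Big\{\tfrac12\operatorname{gon}(C),\ \sqrt{\tfrac74(g-1)}\Big\}.$$

In case (1) we have $g\geq23$, so $\epsilon(L)>6$. By \cite{lpp}, a polarization on an abelian surface with $\epsilon(L)>2(p+2)$ has property $N_p$. For $p=1$ this is the assertion.

In case (2) we have $\epsilon(L)>8$, and we follow the method of \cite{lpp}. Choose a rational $c<\frac12$ with $c\,\epsilon(L)>4$. On the blow-up of the origin, the pull-back of $cL$ minus four times the exceptional curve is ample. A general $\mathbb Q$-divisor in this class gives a $\mathbb Q$-divisor $F\equiv cL$ on $X$ with multiplier ideal $\mathfrak m_0^3$.

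Let $\sigma,\delta:X\times X\to X$ be the sum and the difference. Then $\delta^*F$ has multiplier ideal $\II_\Delta^3$, where $\Delta$ is the diagonal. Moreover
$$L\boxtimes L-\delta^*F\equiv\tfrac12\sigma^*L+(\tfrac12-c)\,\delta^*L$$
is ample. By Nadel's theorem $H^1(\II_\Delta^3\otimes L\boxtimes L)=0$, which implies that $\gamma^2_L$ is surjective.
\qed

\begin{COR}\label{all}
A curve $C$ of gonality at least $13$ lies on an abelian surface if and only if $H^0(K)$ contains a pencil $U$ and a quadratic subspace $W$ of codimension two satisfying \eqref{G1}, \eqref{G2} and \eqref{G3}.
\end{COR}
\proof
Such a curve has genus at least 23 and Clifford index at least 3. If it lies on an abelian surface $X$, let $W$ be the image of $H^0(\OO_X(C))$. Then $W$ is quadratic by lemma (\ref{seshadri}) and \eqref{ring}. Both implications now follow from theorem (\ref{main}).
\qed

\section{The second Gaussian map alone}

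Let $\mathcal P$ be the space of triples $(C,u,v)$, where $C$ is a point of the Teichm\"uller space of genus $g$ with gonality at least 17, and $u,v\in H^0(K)$ have no common zeros. Let $\mathcal Z\subset\mathcal P$ be the complex subspace defined by \eqref{G2}, that is, the zero scheme of the map of vector bundles
$$\gamma^2:I_2(K)\to H^0(K^4)/S^2U\cdot H^0(K^2).$$
Let $\mathcal A\subset\mathcal Z$ be the set of triples such that $C$ lies on an abelian surface $X$ and $u,v$ are restrictions of $1$-forms on $X$.

For $g\geq38$ the set $\mathcal A$ is not empty, because a general curve in the polarization of a general abelian surface of type $(1,g-1)$ is Brill-Noether general (\cite{klm}).

\begin{TEO}\label{local}
If $g\geq38$, then $\mathcal A$ is a union of connected components of $\mathcal Z$, and $\mathcal Z$ is smooth of dimension $g+5$ along $\mathcal A$.
\end{TEO}
\proof
We first show that $\mathcal A$ is closed. Let $(C_n,u_n,v_n)\in\mathcal A$ converge to $(C,u,v)$, and let $X_n$ be the corresponding surfaces. The $H^1(X_n,\Z)\subset H^1(C_n,\Z)$ are primitive Hodge substructures of rank four, on which the intersection form has Pfaffian $g-1$. So they have constant covolume for the Hodge metrics. These metrics converge, hence only finitely many sublattices occur, and we may assume that they all coincide.

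In the limit we get a map $j:C\to X$ to an abelian surface, with $j^*H^0(\Omega^1_X)=\langle u,v\rangle$ and $(j_*C)^2=2g-2$. As $j$ is unramified, it is an \'etale cover, of some degree $m$, of the normalization $\tilde D$ of its image $D$. Then
$$m^2D^2=2g-2=m(2g(\tilde D)-2)\leq mD^2.$$
So $m=1$ and $D$ is smooth, that is, $(C,u,v)\in\mathcal A$.

Now fix a point of $\mathcal A$, with surface $X$ and $L=\OO_X(C)$. Varying $(X,L)$, the curve in $|L|$ and the basis $u,v$, we get a smooth family of dimension $3+(g-2)+4=g+5$. It maps to $\mathcal A$ with discrete fibres, because the periods of $u,v$ determine $X$ and the embedding up to translation. It is therefore enough to prove that the Zariski tangent space of $\mathcal Z$ has dimension at most $g+5$.

Consider a deformation of $(C,u,v)$ over $\C[\eta]/(\eta^2)$. Let $(\kappa^1,\kappa^2)\in H^1(C,\C)^2$ be the derivative of the cohomology classes of $u$ and $v$. Write $x_1=x$, $x_2=y$ and $\partial_k=\partial/\partial x_k$. The flat neighbourhood, the forms $G_w$ and the formulas in the proof of lemma (\ref{forms}) all make sense over $\C[\eta]/(\eta^2)$. The deformed flat neighbourhood is obtained by regluing $Y\subset X$ with the automorphisms $1+\eta\sum_k\kappa^k_{ij}\partial_k$, where the constant cocycles $\kappa^k_{ij}$ represent the $\kappa^k$. Denote by $G_l$ the form associated with $\partial_l$.

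Let $\alpha,\beta\in V$ be the residues of functions $f_\alpha,f_\beta\in H^0(X,\OO_X(C))$, and extend them to forms $\alpha_\eta,\beta_\eta$ on the deformed curve. We can choose local lifts of $\alpha_\eta$ of the form $f_\alpha+\eta h_i$, where the $h_i$ have poles of order at most two along $C$. Then $\ob(\alpha_\eta)$ is $\eta$ times the class of the holomorphic cocycle
$$c_{ij}=h_i-h_j\pm\sum_k\kappa^k_{ij}\partial_kf_\alpha .$$
The cocycle $f_\beta\partial_l(h_i-h_j)$ is a coboundary in $\II^{-4}$, hence
$$G_l(\alpha_\eta,\beta_\eta)=\eta\Tr(f_\beta\,\partial_lc)=\pm\eta\sum_k\Tr(\kappa^k\,f_\beta\,\partial_l\partial_kf_\alpha).$$

For a regular function $h$ on $X\setminus C$, let $\res(h)\in H^1(C,\C)$ be the residue of the class of $h\,dx\wedge dy$ in $H^2(X\setminus C,\C)$. It vanishes if $h$ is a derivative. Up to universal nonzero constants, both $\Tr(\kappa^kh)$ and $\kappa^k\cup\res(h)$ equal the integral of $\kappa^k\wedge h\,dx\wedge dy$ over the boundary of a tubular neighbourhood of $C$. So, up to a nonzero constant,
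\begin{equation}\label{variation}
G_l(\alpha_\eta,\beta_\eta)=\eta\sum_k\kappa^k\cup\res(\partial_kf_\alpha\,\partial_lf_\beta).
\end{equation}

Take $\tilde Q\in I_2(L)$. In the trivialization of $L$ on $X\setminus C$ given by the equation of $C$, it is a relation $\sum q_{ab}f_af_b=0$. Here $f_0=1,f_1,\dots,f_{g-2}$ is a basis of $H^0(\OO_X(C))$ and $q_{ab}=q_{ba}$. Then
$$\gamma^2_L(\tilde Q)=\sum_{k,l}h_{kl}\,dx_k\,dx_l,\qquad h_{kl}=\sum_{a,b\geq1}q_{ab}\,\partial_kf_a\,\partial_lf_b\in H^0(\OO_X(2C)).$$
The restriction of $\tilde Q$ to $C$ lies in $I_2(K)$, and it extends to a quadric $Q_\eta$ containing the deformed canonical curve. By \eqref{Gzero}, the value $G_l(Q_\eta)$ does not depend on the chosen extension, and it is computed by \eqref{variation}. So if the deformation is tangent to $\mathcal Z$, then
$$\kappa^1\cup\res(h_{1l})+\kappa^2\cup\res(h_{2l})=0\qquad(l=1,2).$$

By lemma (\ref{seshadri}), $(h_{kl})$ is an arbitrary symmetric matrix with entries in $H^0(\OO_X(2C))$. Hence $\kappa^1$ and $\kappa^2$ are orthogonal to $\res(H^0(\OO_X(2C)))$.

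We have $H^i(\Omega^j_X\otimes L^n)=0$ for $i,n>0$. Under this hypothesis, Griffiths' theorem (\cite{voibook}, section 6.1) states that the residues of the $2$-forms with a double pole along $C$ fill the vanishing cohomology of $C$. The latter is the orthogonal of $H^1(X,\C)$ in $H^1(C,\C)$. So $(\kappa^1,\kappa^2)\in H^1(X,\C)^2$.

The relation $u\cup v=0$ imposes a further nontrivial linear condition, $\kappa^1\cup v+u\cup\kappa^2=0$. Thus $(\kappa^1,\kappa^2)$ varies in a space of dimension at most 7.

A deformation with $\kappa^1=\kappa^2=0$ is determined by its Kodaira-Spencer class, and this class annihilates $U\cdot V\subset H^0(K^2)$. By the base point free pencil trick $\dim U\cdot V=2g-1$, so these deformations form a space of dimension at most $g-2$. The tangent space of $\mathcal Z$ therefore has dimension at most $7+(g-2)=g+5$.
\qed

\end{document}
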